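\documentclass[pre,aps]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pf}{\noindent{\it Proof.}\ }
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\title{From Particle Insertion to Brownian Motion and Density Relaxation
in Gas over Logarithmic Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an equilibrium gas of hard spheres, an exact relation connects the
collision rate of a marked particle, given its whole past, with the
effect of inserting one more particle. The probability that two
insertions interfere is shown to obey a closed linear inequality. It
follows that the collision history of the marked particle up to time $t$
is within $C\e e^{Ct}$, in total variation, of the linear Boltzmann
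process, $\e$ being the order of the gas parameter. This extends the
derivation of Brownian motion from fewer than $\ln\ln(1/\e)$ to
$c\ln(1/\e)$ mean free times. Linear relaxation of density follows the
linearized Boltzmann equation up to times $c\ln(1/\e)/\ln\ln(1/\e)$.
Correlations between the particle and the gas do survive the
Boltzmann-Grad limit, but they leave molecular chaos intact.
\end{abstract}

\maketitle

\section{Introduction}

The law of large numbers was made for independent trials. Successive
collisions of a molecule are not such trials. All of them are functions
of one initial state, and each deflects a partner which may later act on
the molecule again, directly or through others. Krylov \cite{kr} warned
that frequencies of events along a trajectory need not agree with their
a priori probabilities. So one may ask for how many collisions a molecule
behaves as if its partners were drawn afresh.

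Kuzovlev \cite{k} approached this question through an exact relation
between the relaxation of a density perturbation and the equilibrium
correlations of a marked particle with the gas. He argued that these
correlations survive the Boltzmann-Grad limit. From this he inferred the
failure of molecular chaos and of the law of large numbers, and 1/f noise
in the diffusivity (see also \cite{k2}). The passage to the limit in
\cite{k}, however, rests on estimates which are not proved there.

The rigorous theory points the other way, but covers very few collisions.
Let $\e$ be the diameter of the spheres in units in which the mean free
path and time are of order one. Using Lanford's method \cite{lan}, van
Beijeren, Lanford, Lebowitz and Spohn \cite{blls} obtained the linear
Boltzmann equation for a marked sphere at fixed times, and the linearized
equation for equilibrium fluctuations at short times. Bodineau, Gallagher
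and Saint-Raymond \cite{bgs} derived Brownian motion by reaching times
that diverge more slowly than $\ln\ln(1/\e)$. Foug\`eres \cite{fou}
reduced the error to $\exp(-c|\ln\e|^{1-\alpha})$ for
$t\lesssim(\ln\ln(1/\e))^{3/4-\alpha}$. The linearized equation was
extended to $t=o((\ln\ln(1/\e))^{1/4})$ in \cite{bgss}. Deng, Hani and Ma
\cite{dhm} derived the nonlinear equation for as long as it has a regular
solution (for fluctuations see \cite{oai}); their quantitative range is
again a power of $\ln\ln(1/\e)$. Times of order $\e^{-c}$ are accessible
when the background is frozen \cite{lt} or does not interact with itself
\cite{ms}. For the interacting gas we know of no result beyond the double
logarithm. That scale arises because one follows all the particles which
influence the marked one, exponentially many in $t$, and loses a factor
for each.

Below we follow only two particles at a time. This gives the error
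$C\e e^{Ct}$ for the whole path of the marked sphere
(Theorem~\ref{t1}), and hence Brownian motion and the law of large
numbers up to $t=c\ln(1/\e)$. For linear density relaxation it gives the
error $\e\,[\ln(1/\e)]^{C(1+t)}$ (Theorem~\ref{t2}). Together the two
results evaluate both sides of the relation of \cite{k} at first order
and correct its limiting form.

Several ingredients are old. Invariance of the Gibbs measure is the basis
of \cite{blls,bgs,bgss}. Comparison of a point process with its version
having one added point is the Palm form of Stein's method \cite{bb}, and
comparison of jump processes through their conditional rates goes back to
\cite{kls}. Our ``wakes'' are a form of damage spreading \cite{bck} and
are relatives of collisional clusters \cite{apst}. The new step is the
closed inequality of Lemma~\ref{l2}.

\section{Equilibrium statistical ensemble}

We consider elastic spheres of diameter $\e$ and unit mass on the torus
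$(\mathbb R/L\mathbb Z)^3$, with any $L\ge1$. A configuration $\eta$ is a
finite set of labelled phase points $z_j=(x_j,v_j)$. It is
{\it admissible} if its spheres do not overlap. Put
\[
M(v)=(2\pi)^{-3/2}e^{-|v|^2/2},\qquad m(v)=e^{-|v|^2/4},\qquad
\mu=\e^{-2}.
\]
The grand canonical measure $\PP$, with expectation $\E$, gives
admissible $N$-particle configurations a weight proportional to
$(\mu^N/N!)\prod_jM(v_j)\,dz_j$. Throughout, $\e$ is smaller than an
absolute constant, and $C$ denotes absolute constants which may change
from line to line. In particular, $C$ does not depend on $L$.

Call a motion {\it regular} if its collisions are binary, non-grazing and
finite in number on bounded time intervals. Almost every admissible
configuration has a regular motion $\eta(t)$, and the flow preserves
$\PP$ \cite{al,cip}. Velocities are taken right-continuous. Regularity is
invariant under translations and Galilean boosts. Hence, by Fubini's
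theorem, for {\it every} phase point $a$ the enlarged configuration
$\eta+a$ is almost surely regular when admissible.

Let $\chi_a(\eta)$ be the indicator that all centres of $\eta$ are
farther than $\e$ from that of $a=(x,v)$. The definition of $\PP$ gives
the insertion identity \cite{nz}
\begin{equation}
\E\sum_{a\in\eta}F(a,\eta-a)=\mu\int da\,M(v)\,\E[\chi_aF(a,\eta)].
\label{ins}
\end{equation}
By iteration, all correlation functions are bounded by those of the
Poisson gas of density $\mu$. In particular, $p=\E\chi_a$ satisfies
$1-C\e\le p\le1$.

For a sphere $b=(x,v)$ in contact with $c=(x+\e\omega,u)$, $|\omega|=1$,
we write
\begin{gather*}
d\sigma_v=M(u)\,((v-u)\cdot\omega)_+\,du\,d\omega,\qquad
\Gamma(v)=\int d\sigma_v\le C(1+|v|),\\
v'=v-((v-u)\cdot\omega)\,\omega,\qquad u'=u+((v-u)\cdot\omega)\,\omega,
\qquad b'=(x,v'),\qquad c'=(x+\e\omega,u').
\end{gather*}
A pair in contact is {\it incoming} if $(v-u)\cdot\omega>0$ and
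{\it outgoing} if $(v-u)\cdot\omega<0$.

Let $b(s)=(x+sv,v)$ move freely without acting on the gas. A {\it hit} of
$b$ is a pair $(s,c)$ such that $c\in\eta(s)$ is in incoming contact with
$b(s)$. For $F\ge0$,
\begin{equation}
\E\sum_{{\rm hits},\ s\le t}F(s,c,\eta(s)-c)
=\int_0^tds\int d\sigma_v\,\E[\chi_cF(s,c,\eta)].
\label{hit}
\end{equation}
Indeed, for a measure-preserving flow the mean sum over crossings of a
hypersurface equals the integral against the flux measure, which is the
invariant density times normal velocity times area (see \cite{cip},
Chap.~4). Here the area element is $\e^2d\omega$, extracting $c$ by
(\ref{ins}) gives a factor $\mu$, and $\mu\e^2=1$.

The same formula holds for a prescribed piecewise free path. It also
holds for {\it exits}, that is outgoing contacts, with $d\sigma_v$
replaced by $d\sigma_v^-=M(u)((u-v)\cdot\omega)_+du\,d\omega$. An event
which is null for the right side of (\ref{hit}) almost surely occurs at
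no hit. Also, almost every contact configuration, in the sense of flux,
has a regular motion, because a set of positive flux sweeps out positive
volume.

The gas with a marked sphere $a$ is described by the measure
\[
Q(da,d\eta)=L^{-3}M(v)\,da\;\chi_a(\eta)\,\PP(d\eta).
\]
It has mass $p$ and is invariant under the motion of $\eta+a$. We write
$Q[\cdot]$ for the integral against it. The {\it history} $h_t$ of the
marked sphere consists of $v(0)$ and of the triples $(t_i,u_i,\omega_i)$
giving the time, the partner's incoming velocity and the contact
direction of each collision in $(0,t]$. It determines the displacement
$X(s)=\int_0^sv$ for $s\le t$. Let $P^\e_t$ be the law of $h_t$ under
$Q/p$.

Molecular chaos predicts instead the law $P^B_t$ of the {\it Boltzmann
process}. In it $v(0)$ is Maxwellian, collisions with parameters
$(u,\omega)$ occur at rate $d\sigma_v$ whatever the past, and each
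changes $v$ to $v'$. The generator of its velocity is
$\mathcal L_1g(v)=\int d\sigma_v\,[g(v')-g(v)]$.

\section{Insertion, time symmetry and an exact relation for collisions}

Let $z_j(t)$ be the motion of $\eta$, and $z_j^a(t)$ that of $\eta+a$.
Denote by $I_a(t)$ the set consisting of the label of $a$ and of all $j$
such that $z_j^a(s)\ne z_j(s)$ for some $s\le t$. The {\it wake} of $a$
in $\eta$ is the set of points
\[
\Delta_a(t)=\{x_j(t),\ x_j^a(t):\ j\in I_a(t)\},
\]
where the inserted sphere contributes only its actual position. The wakes
of $a$ and $b$ {\it meet by time} $t$ if
${\rm dist}(\Delta_a(s),\Delta_b(s))\le\e$ for some $s\in(0,t]$. Here $a$
and $b$ have different labels and are inserted separately. Our basic
quantity is
\begin{equation}
R_t(a,b)=\PP\big(\chi_a=\chi_b=1\ \text{and the wakes of $a$ and $b$ meet
by time}\ t\big).
\label{R}
\end{equation}
It is invariant under a common translation of $a$ and $b$.

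\begin{lemma}\label{l1}
Let $a,b$ be farther than $\e$ apart or form an outgoing pair. Let
$\eta$, $\eta+a$, $\eta+b$ and $\eta+a+b$ be admissible and regular.
Suppose that the wakes do not meet by time $t$. Then
$I_a(t)\cap I_b(t)=\emptyset$, and on $[0,t]$ the motion of $\eta+a+b$ is
\[
\tilde z_j=z_j^a\ \ (j\in I_a(t)),\qquad
\tilde z_j=z_j^b\ \ (j\in I_b(t)),\qquad
\tilde z_j=z_j\ \ \text{otherwise}.
\]
The history of $a$ is the same in $\eta+a+b$ as in $\eta+a$.
\end{lemma}

\pf A common label $j$ would put $x_j(t)$ in both wakes. So the two sets
are disjoint and $\tilde z$ is well defined. Fix $s\in(0,t]$. If
$j\notin I_b(s)$ then $\tilde z_j=z_j^a$ on $[0,s]$, and similarly with
$a,b$ exchanged. Thus any two spheres either both follow $z^a$ up to time
$s$, or both follow $z^b$, or lie in different wakes and are farther than
$\e$ apart. Hence $\tilde z$ has no overlaps, and each of its contacts is
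an elastic collision.

It remains to check that every jump of $\tilde v_j$, at time $s$ say, has
its partner present in $\tilde z$. Note that
\begin{equation}
x_i^a(s)\notin\Delta_b(s)\quad\Longrightarrow\quad i\notin I_b(s),
\label{imp}
\end{equation}
since $i\in I_b(s)$ implies $x_i^a(s)=x_i(s)\in\Delta_b(s)$. Suppose
first that $j\in I_a(s)$. Its partner $i$ in $z^a$ is at distance $\e$
from a point of $\Delta_a(s)$, so it is not in $\Delta_b(s)$. By
(\ref{imp}), $i$ follows $z^a$ up to time $s$. This also proves the last
assertion of the lemma. The case $j\in I_b(s)$ is symmetric.

If $j$ is in neither set, it has the same jump in $z^a$ and in $z^b$. The
jump determines $\omega$, so the partner's centre is the same point in
both motions. That point lies outside at least one of the wakes, and
(\ref{imp}) or its mirror image applies. Therefore $\tilde z$ obeys the
hard-sphere laws, and it coincides with the regular motion having the
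same initial data. \done

Now let $F(s,h,u,\omega)$ be any bounded measurable function. Apply the
flux formula to the collisions of the marked sphere, and use the
invariance of $Q$ to take the collision time as the origin. We obtain the
exact relation
\begin{multline}
Q\Big[\sum_{t_i\le t}F(t_i,h_{t_i-},u_i,\omega_i)
-\int_0^tds\int d\sigma_{v(s)}F(s,h_s,u,\omega)\Big]\\
=\int_0^tds\;Q\Big[\int d\sigma_v\,
\big\{\chi_cF(s,h_s^{c},u,\omega)-F(s,h_s^0,u,\omega)\big\}\Big].
\label{exact}
\end{multline}
Here $h_s^0$ is the history of $a$ during the preceding interval of
length $s$, found by running $\eta+a$ backward. The history $h_s^c$ is
found in the same way from $\eta+a+c$, where $c=(x+\e\omega,u)$.

The left side of (\ref{exact}) is the defect of molecular chaos, tested
against an arbitrary function of the past. The right side is the response
of that past to one inserted sphere.

Reversal of all velocities preserves $\PP$ and turns $(a,c)$ into an
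outgoing pair of weight $M(v)\,dv\,d\sigma_v^-$. Call this measure
$\pi_0$. It is also the image of $M(v)\,dv\,d\sigma_v$ under
$(b,c)\mapsto(b',c')$. By Lemma~\ref{l1}, $h_s^c=h_s^0$ unless the wakes
of the reversed pair meet by time $s$. So for $|F|\le1$,
\begin{equation}
\big|\text{left side of (\ref{exact})}\big|
\le C\e t+2\int_0^tds\int R_s\,d\pi_0 .
\label{defect}
\end{equation}

\section{Dynamical correlations and their closed inequality}

One might expect an equation for two wakes to involve three, and so on,
as in the BBGKY hierarchy. For an upper bound this does not happen. At a
hit, the rest of the gas is again dominated by the equilibrium measure,
and every way in which superposition can fail involves just two wakes.

Let $G_t(a,b)=1$ if the free motions $a(s),b(s)$ come within distance
$\e$ for some $s\in(0,t]$, and $G_t(a,b)=0$ otherwise. For a symmetric
function $R$ of pairs define
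\begin{equation}
\mathcal BR(a,b)=\int d\sigma_{v_b}\,
\big[R(b',c')+R(a,b')+R(a,c')+R(a,c)\big]\;+\;(a\leftrightarrow b).
\label{B}
\end{equation}

\begin{lemma}\label{l2}
For all $a,b$ and $t\ge0$,
\begin{equation}
R_t(a,b)\le G_t(a,b)+\int_0^t\mathcal BR_{t-s}\big(a(s),b(s)\big)\,ds .
\label{closed}
\end{equation}
\end{lemma}

\pf We may assume $G_t(a,b)=0$. Until the first hit of $a$ or $b$, the
two wakes consist only of the two freely moving centres. So on the event
in (\ref{R}) there is a first hit, at a time $s\le t$. By symmetry let it
be a hit of $b$ by $c$. Put $\eta'=\eta(s)-c$, and write $a,b$ for
$a(s),b(s)$.

By (\ref{hit}), almost surely no sphere of $\eta'$ is at distance exactly
$\e$ from $a$, $b$ or $c$. Nor is $c$ at distance exactly $\e$ from $a$,
since $a$ and $b$ have different centres. As the hit is the first one,
all these distances exceed $\e$. Thus the wakes have not met by time $s$,
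and each of $a,b',c',c$ can be inserted in $\eta'$. Again by (\ref{hit}),
the motions of $\eta'$ and of these four enlargements are almost surely
regular.

From time $s$ on, the motions of $\eta$ and of its two original
enlargements are those of
\[
\eta'+c,\qquad \eta'+c+a,\qquad \eta'+b'+c'.
\]
Let $I$ and $\Delta$ now refer to insertions in $\eta'$. Suppose that for
none of the four pairs $(b',c')$, $(a,b')$, $(a,c')$, $(a,c)$ do the
wakes in $\eta'$ meet by time $t-s$.

Apply Lemma~\ref{l1} to $(a,c)$. The labels on which $\eta'+c+a$ differs
from $\eta'+c$ are those of $I_a$, and their two trajectories are those
in $\eta'+a$ and in $\eta'$. So the original wake of $a$ continues as
$\Delta_a$.

Apply Lemma~\ref{l1} to $(b',c')$. A label $j$ on which $\eta'+b'+c'$
differs from $\eta'+c$ belongs to $I_{b'}\cup I_{c'}\cup I_c$. Each of
its positions in these two motions is either a perturbed position from
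one of the three wakes, or its position in the motion of $\eta'$. The
latter lies in any wake whose label set contains $j$. So the original
wake of $b$ continues inside $\Delta_{b'}\cup\Delta_{c'}\cup\Delta_c$.

By our supposition this union stays farther than $\e$ from $\Delta_a$.
Hence the original wakes do not meet by time $t$, a contradiction.

The indicator of the event in (\ref{R}) is therefore at most the sum,
over {\it all} hits of $a$ and of $b$, of the indicators of the four
corresponding events in $\eta'$. These depend only on $(s,c,\eta')$.
Formula (\ref{hit}) with $\chi_c\le1$ gives (\ref{closed}). \done

\section{Brownian motion in the Boltzmann-Grad gas}

To iterate (\ref{closed}) we must cope with the unbounded collision rate.
The weight $m$ does this, by bounds of Grad's type \cite{grad}. Define
kernels $K_0$ and $K_1$ by
\[
\int d\sigma_v\,g(v')=\int K_0(v,w)g(w)\,dw,\qquad
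\int d\sigma_v\,g(u)=\int K_1(v,w)g(w)\,dw .
\]
Under $((v-u)\cdot\omega)_+d\omega$, the point $v'$ is uniform on the
sphere with diameter $[v,u]$, and $u'$ is its antipode. So $u'$ also has
the kernel $K_0$.

\begin{lemma}\label{l3}
Let $\kappa(w)=C(|w|^{-1}+|w|)e^{-|w|^2/8}$. For $i=0,1$ and $F\ge0$,
\begin{gather}
m(v)K_i(v,w)\le\kappa(v-w)\,m(w),\label{k1}\\
\int dv\,m(v)\int d\sigma_v\,F(v',u')\le
C\iint m(v)m(w)F(v,w)\,dv\,dw .\label{k2}
\end{gather}
\end{lemma}

\pf Integrate out the part of $u$ orthogonal to $\omega$ and use polar
coordinates for $v-v'$. This gives
\[
K_0(v,w)=(2\pi)^{-1/2}|v-w|^{-1}e^{-(w\cdot\omega)^2/2},\qquad
\omega=(v-w)/|v-w| .
\]
Put $\alpha=v\cdot\omega$ and $\beta=w\cdot\omega$. Since
$|v|^2-|w|^2=\alpha^2-\beta^2$, the exponent in $m(v)K_0(v,w)/m(w)$ is
$-(\alpha^2+\beta^2)/4\le-|v-w|^2/8$. Next, $K_1(v,w)=\pi|v-w|M(w)$ and
$m(v)m(w)\le e^{-|v-w|^2/8}$. This proves (\ref{k1}).

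By conservation of energy, $m(v)M(u)=Cm(v')m(u')m(u)$. Scattering
preserves the flux measure. So the density of $(v',u')$ on the left of
(\ref{k2}) is $Cm(v')m(u')\,r\,\overline m$, where $r=|v'-u'|/2$ and
$\overline m$ is the mean of $m$ over a sphere of radius $r$. The part of
any sphere inside a ball of radius $r_1$ has area at most $4\pi r_1^2$,
so the integral of $m$ over any sphere is at most $C$. Therefore
$r\,\overline m\le\min(r,C/r)\le C$. \done

\begin{lemma}\label{l4}
Let $\pi$ be a measure on outgoing pairs under which the two velocities
have joint density at most $m(v)m(w)$. Then for all $t\ge0$,
\begin{equation}
\int R_t\,d\pi\le C\e\,e^{Ct}.
\label{ring}
\end{equation}
\end{lemma}

\pf {\it Expansion.} Iterate (\ref{closed}). A term of order $n$ has
steps at times $0<t_1<\dots<t_n<t$, with free motion between them, and
ends with the factor $G_{t-t_n}$. Each step is one of the eight terms of
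(\ref{B}). We call it a {\it restart} if the new pair consists of the two
spheres which have just collided. Any other step moves one member of the
pair by at most $\e$ and changes its velocity by the kernel $K_0$ or
$K_1$.

The weights of the steps do not depend on positions or times. By
Lemma~\ref{l3}, after $j$ steps of given types the velocities of the pair
have joint density at most $C^jm(v)m(w)$. Since $R\le1$, the remainder
after $n$ iterations is at most $C^{n+1}t^n/n!$, which tends to zero.

Fix $n$, the types of the steps and their times. Let $J$ be the integral
of the final factor $G$ over all other variables. Then $J\le C^{n+1}$.
Let the last restart be step $j$, with $j=0$ and $t_0=0$ if there is
none. Just after $t_j$ the pair is outgoing. Its members then have
successive velocities $v_0,\dots,v_{n_1}$ and $w_0,\dots,w_{n_2}$, where
$n_1+n_2=n-j$. By (\ref{k1}) their joint density is at most
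\begin{equation}
C^j\,m(v_{n_1})\,m(w_{n_2})\prod_{i=1}^{n_1}\kappa(v_i-v_{i-1})
\prod_{i=1}^{n_2}\kappa(w_i-w_{i-1}).
\label{walk}
\end{equation}
We take as variables $v_*=v_{n_1}$, $w_{n_2}$ and the velocity
increments. In them (\ref{walk}) is a product.

{\it Geometry.} Let $y(\theta)$ be the integral of the relative velocity
over $[t_j,t_j+\theta]$, the velocities being kept constant after the
last step. It differs from the relative position of the pair by at most
$(n+1)\e$. Let $\|y\|$ denote the distance from $y$ to $L\mathbb Z^3$.
Then $G=1$ requires
\[
\|y(\theta)\|\le\ell:=(n+2)\e\qquad\text{for some }\
\theta\in[t_n-t_j,\,t].
\]
We have $y(\theta)=\theta v_*+y_0(\theta)$, where $y_0$ does not depend
on $v_*$. Also $|\dot y|\le|v_*|+V$, where $V$ is $|w_{n_2}|$ plus the
sum of the moduli of the increments.

Changing variables to $\theta v_*+y_0$ and summing the Gaussian over
$L\mathbb Z^3$, we get, uniformly in $y_0$ and $L\ge1$,
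\begin{equation}
\int(1+|v_*|)\,m(v_*)\,{\bf1}\{\|\theta v_*+y_0\|\le2\ell\}\,dv_*
\le C\ell^3(1+\theta^{-3}).
\label{spread}
\end{equation}
The function $\min\{1,(2-\|y\|/\ell)_+\}$ has Lipschitz constant
$1/\ell$. Following it along $y(\theta)$ we find, for $0<s\le t$,
\[
{\bf1}\Big\{\min_{[s,t]}\|y\|\le\ell\Big\}\le{\bf1}\{\|y(s)\|\le2\ell\}
+\frac1\ell\int_s^t|\dot y|\,{\bf1}\{\|y(\theta)\|\le2\ell\}\,d\theta .
\]
By (\ref{spread}), the integral of this against $m(v_*)dv_*$ is at most
$C(1+V)[\ell^3(1+s^{-3})+\ell^2(t+s^{-2})]$. Now integrate over the other
variables in (\ref{walk}), and absorb powers of $n+2$ in $C^{n+1}$. For
$s<\e$ use the trivial bound instead. The event
$\min_{[s,t]}\|y\|\le\ell$ thus has weight at most
\begin{equation}
C^{n+1}\big[\min(1,\e^2/s^2)+\e^2(1+t)\big].
\label{geo}
\end{equation}

If $j<n$, then $J$ is bounded by (\ref{geo}) with $s=t_{j+1}-t_j$.

If $j=n$, the outgoing pair moves freely and can touch again only through
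another periodic image. This requires $\theta|v_0-w_0|\ge L-2\e\ge1/2$.
Then either $\theta\ge\sqrt\e$, and (\ref{geo}) applies with $s=\sqrt\e$,
or $|v_0-w_0|\ge1/(2\sqrt\e)$, which has weight at most $C^{n+1}\e$ by
Chebyshev's inequality. So in this case $J\le C^{n+1}\e(1+t)$.

{\it Summation.} Integrate over the gaps $t_{i+1}-t_i$, using
$\int_0^\infty\min(1,\e^2/s^2)\,ds=2\e$, and sum over the $8^n$ types:
\[
\int R_t\,d\pi\le\e\sum_{n\ge1}\frac{C^{n+1}t^{n-1}}{(n-1)!}
+\e(1+t)\sum_{n\ge0}\frac{C^{n+1}t^n}{n!}\le C\e e^{Ct}.
\]
\done

We can now return to the exact relation (\ref{exact}).

\begin{theorem}\label{t1}
There is an absolute constant $C_0$ such that, for all sufficiently small
$\e$, all $L\ge1$ and all $t\ge0$,
\begin{equation}
\sup_A\big|P_t^\e(A)-P_t^B(A)\big|\le C_0\,\e\,e^{C_0t}.
\label{main}
\end{equation}
The supremum is over all measurable sets of histories.
\end{theorem}

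\pf By (\ref{k1}), the Boltzmann process started at $v$ makes at least
$n$ jumps by time $t$ with probability at most $(Ct)^n/(n!\,m(v))$. So it
does not explode. Let $U(s,h)\in[0,1]$ be its probability of ending in
$A$ when continued from the history $h$ at time $s$. Put
\[
F(s,h,u,\omega)=U\big(s,h\oplus(s,u,\omega)\big)-U(s,h),
\]
where $\oplus$ appends a collision. Then $|F|\le1$. Conditioning on the
next jump shows that, for fixed $h$ with final velocity $v$, the function
$U$ is absolutely continuous in $s$ and
$\partial_sU=-\int d\sigma_v\,F$. Hence for every history with finitely
many collisions, and in particular for the mechanical one,
\[
{\bf1}_A(h_t)-U(0,h_0)=\sum_{t_i\le t}F(t_i,h_{t_i-},u_i,\omega_i)
-\int_0^tds\int d\sigma_{v(s)}F(s,h_s,u,\omega).
\]
Under $Q/p$ the initial velocity is exactly Maxwellian, so the mean of
the left side is $P_t^\e(A)-P_t^B(A)$. The mean of the right side is
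bounded by (\ref{defect}), divided by $p$. Finally, $M\le m$ and
(\ref{k2}) show that $\pi_0/C$ satisfies the hypothesis of
Lemma~\ref{l4}. \done

For $T\le\ln(1/\e)/(2C_0)$ the error (\ref{main}) is at most
$C_0\sqrt\e$. So every limit theorem in law for the Boltzmann process on
$[0,T]$ holds for the mechanical particle too. The velocity of that
process is stationary, ergodic and reversible, and has a spectral gap.
Its integral therefore satisfies the invariance principle (\cite{kv}; see
\cite{bgs} for this process). We conclude that if $\e\to0$ and
$T\to\infty$ with $T\le\ln(1/\e)/(2C_0)$, and $L\ge1$ is arbitrary, then
\begin{equation}
\Big(\frac{X(sT)}{\sqrt T}\Big)_{0\le s\le1}\Longrightarrow\sqrt{2D}\;W,
\qquad \frac{n(T)}{T}\longrightarrow\int M\Gamma\,dv=4\sqrt\pi
\quad\text{in probability}.
\label{bm}
\end{equation}
Here $W$ is standard Brownian motion in $\mathbb R^3$,
$D=\frac13\int M\,v\cdot(-\mathcal L_1)^{-1}v\,dv$, and $n(T)$ is the
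number of collisions of the marked sphere.

\section{Relaxation of density and surviving correlations}

We turn to the other side of the relation of \cite{k}. In this section
\[
\Lambda=\ln(1/\e),\qquad 1\le L\le\Lambda,\qquad 0\le t\le\Lambda .
\]
Fix $k\in(2\pi/L)\mathbb Z^3$, $k\ne0$. For real functions $f,\psi$ of
velocity with $|f|,|\psi|\le1$, put
\[
\xi_t^f(\eta)=\sum_je^{ik\cdot x_j(t)}f(v_j(t)),\qquad
S_t(\psi,f)=\frac{1}{\mu L^3}\,\E\big[\,\overline{\xi_0^\psi}\,\xi_t^f\big].
\]
Kinetic theory predicts the value $\int M\psi g_t\,dv$, where
\[
g_t=e^{t(ik\cdot v+\mathcal L)}f,\qquad \mathcal L=\mathcal K-\Gamma,
\qquad \mathcal Kg(v)=\int d\sigma_v\,[g(v')+g(u')-g(u)].
\]
By (\ref{k1}), $\mathcal K$ is bounded on $L^1(m\,dv)$ and on
$L^2(M\,dv)$, and the Duhamel series in $\mathcal K$ defines the same
$g_t$ in both spaces.

Since $\xi$ is a sum over all particles, we need a bound on the size of a
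wake which remains valid after wakes have met.

\begin{lemma}\label{l5}
There is an absolute constant $C_1$ with the following property. Let
$H=\Lambda^{C_1(1+t)}$, and let
$q(v)=\PP(\chi_a=1,\ |I_a(t)|>H/2)$ for $a=(x,v)$. Then
$\int Mq\,dv\le C\e^{16}$.
\end{lemma}

\pf Let $A$ be a set of $r$ inserted spheres. Compare the motions of
$\eta$ and $\eta+A$ during a short time $\tau$. Call the spheres of $A$
{\it captured}, and capture any other sphere as soon as it collides with
a captured one in either motion. The uncaptured spheres move identically
in both motions. Between captures they form an autonomous system. The
captured spheres form two autonomous systems, one for each motion, whose
paths are determined by $A$ and the data of earlier captures.

To bound the probability of at least $n\ge r$ captures, apply (\ref{hit})
to these paths $n$ times in succession, each time discarding the
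condition that the hit be the first. What results is Lanford's short-time
estimate \cite{lan}, as follows. Let $u_1,\dots,u_n$ be the velocities at
capture, and put $\mathcal E=\sum_A|v_i|^2+\sum_l|u_l|^2$. Each captured
system has at most $2n$ spheres and energy at most $\mathcal E/2$. So the
flux factor at capture $l$, summed over paths, is at most
$C(\sqrt{n\mathcal E}+n|u_l|)$. By the inequality of arithmetic and
geometric means, the product of these factors is at most
$(C\sqrt{n\mathcal E})^n$. The Maxwellian mean of $\mathcal E^{n/2}$ is
at most $(Cn)^{n/2}$, and the ordered times give $\tau^n/n!$. Thus the
probability, averaged over Maxwellian velocities of $A$, is at most
$(C\tau)^n$. Fix $\tau$ so that this is at most $e^{-n}$.

Call a configuration {\it good} if the removal of any subset $A$ changes,
during time $\tau$, the trajectories of at most
$41\lceil\Lambda\rceil|A|$ spheres, those of $A$ included. Apply
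(\ref{ins}) $r$ times and take $n=40\lceil\Lambda\rceil r$. Since
$\mu L^3\le\e^{-3}$,
\[
\PP(\text{not good})\le\sum_{r\ge1}\frac{(\mu L^3)^r}{r!}\,\e^{40r}
\le C\e^{37}.
\]
Under $Q$ the law of $\eta$ is at most $\PP$. The law of $\eta+a$, with
the mark forgotten, has density $N/(\mu L^3)$ with respect to $\PP$, and
this density has second moment at most 2. By invariance and the
Cauchy-Schwarz inequality, both motions are good at all times
$j\tau\le t$, outside a set of $Q$-measure $C\Lambda\e^{18}$.

At time $j\tau$ the two configurations coincide after the labels of
$I_a(j\tau)$ are removed. Comparing each with the motion of this common
part gives $|I_a((j+1)\tau)|\le82\lceil\Lambda\rceil\,|I_a(j\tau)|$.
Hence $|I_a(t)|\le(82\lceil\Lambda\rceil)^{1+t/\tau}\le H/2$ for a
suitable $C_1$. \done

\begin{theorem}\label{t2}
Under the assumptions of this section,
\begin{equation}
\Big|S_t(\psi,f)-\int M\psi\,g_t\,dv\Big|
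\le(1+|k|)\,\e\,\Lambda^{C(1+t)} .
\label{lin}
\end{equation}
For bounded $k$ the error is thus $O(\sqrt\e)$ up to
$t=c\Lambda/\ln\Lambda$, with an absolute constant $c>0$.
\end{theorem}

\pf {\it Response to one sphere.} Write $\xi=\xi^f$ and
$\delta_a(s)=\xi_s(\eta+a)-\xi_s(\eta)$. Then
$|\delta_a(s)|\le2|I_a(t)|$ for $s\le t$. Let
$\Theta(z)=z\,{\bf1}\{|z|\le3H\}$. By translation invariance,
\[
\E[\chi_a\Theta(\delta_a(s))]=e^{ik\cdot x}g_s^\e(v),\qquad
|g_s^\e|\le3H,\qquad g_0^\e=pf .
\]
Fix $\theta\le t$ and a free path $b(s)$, and consider, for
$0\le s\le\theta$,
\[
Z(s)=\chi_{b(s)}(\eta(s))\;
\Theta\big(\xi_{\theta-s}(\eta(s)+b(s))-\xi_{\theta-s}(\eta(s))\big).
\]
As long as no sphere overlaps $b(s)$, the configuration $\eta(s)+b(s)$
follows the true dynamics, so $Z$ is constant. Hence $Z$ changes only at
hits and exits. Let $\eta'=\eta(s)-c$, and omit the time argument
$\theta-s$. At a hit, $Z$ falls to zero from
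\[
\chi_b(\eta')\,\Theta\big(\xi(\eta'+b'+c')-\xi(\eta'+c)\big).
\]
At an exit it jumps from zero to
\[
\chi_b(\eta')\,\Theta\big(\xi(\eta'+b+c)-\xi(\eta'+c)\big).
\]
By Lemma~\ref{l1}, the arguments of $\Theta$ are
$\delta_{b'}+\delta_{c'}-\delta_c$ and $\delta_b$, unless the wakes of
$(b',c')$, respectively $(b,c)$, meet. Moreover, $\Theta$ is additive on
three terms of modulus at most $H$. Inserting or removing a factor $\chi$
costs at most $CH\e$ in the mean. Replacing $e^{i\e k\cdot\omega}$ by 1
costs at most $CH\e|k|$.

Taking the mean of $Z(0)-Z(\theta)$ with the help of (\ref{hit}), we get
for almost every $v$
\begin{equation}
g_\theta^\e=p\,e^{i\theta k\cdot v}f
+\int_0^\theta e^{i(\theta-s)k\cdot v}\,(\mathcal Lg_s^\e+\rho_s)\,ds,
\label{duh}
\end{equation}
where
\[
|\rho_s(v)|\le CH\int d\sigma_v\,
\big[\e(1+|k|)+R_s(b',c')+q(v')+q(u')+q(u)\big]
+CH\int d\sigma_v^-\,\big[\e+R_s(b,c)\big].
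\]

{\it The remainder.} Integrate this bound against $m(v)\,dv$. The term
with $R_s(b',c')$ gives $C\e e^{Cs}$, by (\ref{k2}) and Lemma~\ref{l4}.
In the term with $R_s(b,c)$, the velocities have density at most
$C(1+|v|)m(v)m(u)$. The region $|v|\le\Lambda$ gives $C\Lambda\e e^{Cs}$
by Lemma~\ref{l4}, and the region $|v|>\Lambda$ gives at most $C\e$. By
(\ref{k1}), H\"older's inequality and Lemma~\ref{l5}, the terms with $q$
give
\[
C\int mq\,dv\le C\Big(\int Mq\,dv\Big)^{1/4}\le C\e .
\]
Therefore $\|\rho_s\|_{L^1(m)}\le CH\Lambda(1+|k|)\,\e\,e^{Cs}$.

At fixed $v$, equation (\ref{duh}) is equivalent to
\[
g_\theta^\e=p\,e^{\theta(ik\cdot v-\Gamma)}f+\int_0^\theta
e^{(\theta-s)(ik\cdot v-\Gamma)}(\mathcal Kg_s^\e+\rho_s)\,ds .
\]
The function $g$ satisfies the same equation with $p=1$ and $\rho=0$.
Since $\Gamma\ge0$ and $\mathcal K$ is bounded on $L^1(m)$, Gronwall's
inequality bounds $\|g_t^\e-g_t\|_{L^1(m)}$ by the right side of
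(\ref{lin}).

{\it From response to correlation.} By (\ref{ins}),
\begin{equation}
S_t(\psi,f)=\frac1{L^3}\int da\,M\psi\,e^{-ik\cdot x}\,
\E[\chi_a\delta_a(t)]
+\frac{\int M\psi\,dv}{L^3}\;\E[Y\xi_t],\qquad
Y=\int e^{-ik\cdot x}\chi_a\,dx .
\label{cov}
\end{equation}
We have $|\delta_a|\le2N+1$ and $\E N^2\le2\e^{-6}$. So, by
Lemma~\ref{l5} and the Cauchy-Schwarz inequality, the first term differs
from $\int M\psi g_t^\e\,dv$ by at most $C\e^5$.

For the second term, let $n_x$ be the number of centres within $\e$ of
$x$. Then $\chi_a=1-n_x+(n_x-1)_+$. As $k\ne0$, this gives
$|Y|\le C\e^3(|\xi_0^1|+N_2)$, where $N_2$ is the number of pairs of
centres within $2\e$ of each other. The Poisson bound on correlation
functions gives $\E N_2^2\le C\e^{-2}L^6$.

Put $S_*=\sup_{|f|\le1}S_0(f,f)$, which is finite. By invariance,
$\E|\xi_t|^2\le S_*\mu L^3$. So the second term of (\ref{cov}) is at most
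$C\e(S_*+L^{3/2}S_*^{1/2})$ in modulus. At $t=0$ the first term is at
most 1, and it follows that $S_*\le C$. The second term is therefore at
most $C\e\Lambda^{3/2}$ at all times. Since $M\le m$, this proves
(\ref{lin}). \done

Now perturb the equilibrium weight by the factor $\prod_j[1+\phi(x_j)]$,
as in \cite{k}. The unperturbed density is $\nu_0=p\mu$. To first order
in $\phi$, the Fourier component of $\nu(t,x)/\nu_0-1$ is that of $\phi$
multiplied by $S_t(1,1)/p$. Splitting the double sum in $S_t$ into equal
and distinct labels gives
\begin{equation}
S_t(1,1)/p=\widehat W_1(t,k)+\widehat\Upsilon(t,k).
\label{first}
\end{equation}
Here $\widehat W_1$ is the characteristic function of $X(t)$. The term
$\widehat\Upsilon$ is the Fourier transform of the change in the density
of the other particles at time $t$, given the starting point of the
marked one. In the notation of \cite{k} that change is
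$\nu_0(\Upsilon_1-1)$, and (\ref{first}) is the first order of the exact
relation (26) there.

Theorems~\ref{t1} and~\ref{t2} evaluate every term of (\ref{first}). In
particular,
\begin{equation}
\widehat\Upsilon(t,k)=\int M\,\Big[e^{t(ik\cdot v+\mathcal L)}1
-e^{t(ik\cdot v+\mathcal L_1)}1\Big]\,dv
+O\big((1+|k|)\,\e\Lambda^{C(1+t)}\big).
\label{ups}
\end{equation}
The integral does not vanish identically. The Taylor expansions in $t$ of
its two parts agree through second order. Their third derivatives at
$t=0$ are $-\int M\,(k\cdot v)\,\mathcal L(k\cdot v)\,dv$ and the same
expression with $\mathcal L_1$. The first is zero, by conservation of
momentum. The second equals
$\frac16|k|^2\int M\,dv\int d\sigma_v\,|v'-v|^2=\frac83\sqrt\pi\,|k|^2$.
So the integral in (\ref{ups}) is $-\frac49\sqrt\pi\,|k|^2t^3+o(t^3)$.

\section{Discussion and resume}

The chain (\ref{exact}) $\to$ (\ref{closed}) $\to$ (\ref{ring}) $\to$
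(\ref{main}) replaces the infinite hierarchy by one inequality for pairs.
For hard spheres it allows us to separate three assertions of \cite{k}.

First, correlations between a marked particle and the gas do survive the
Boltzmann-Grad limit. Formula (\ref{ups}) gives the simplest of them. It
reflects the momentum which the particle hands to its partners and which
the gas as a whole keeps.

Second, this very correlation is the one that \cite{k} discards through
its estimate (31). The limiting relation (37) of that paper would make
linear density relaxation equal to self-diffusion. It must be completed
by the term (\ref{ups}). At fixed times this could already be read from
\cite{blls,bgss}. What is new here is the time range and the power-law
error.

Third, the surviving correlations do not spoil the statistics of the
particle's own collisions. For $c\ln(1/\e)$ mean free times, no test
applied to its entire history distinguishes it from the Boltzmann process
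with an advantage greater than $C_0\sqrt\e$. The bound is uniform in the
volume, so the volume may be sent to infinity first, as in \cite{k}. By
(\ref{bm}), the collision frequency has a non-random limit and the
displacement is asymptotically Gaussian in this range.

The results have definite limits. They concern three-dimensional hard
spheres in the grand canonical ensemble. Theorem~\ref{t1} controls the
law of the whole path in total variation, whereas \cite{bgs,fou} estimate
one-time densities in the supremum norm. Theorem~\ref{t2} concerns linear
response, in a box of side at most $\ln(1/\e)$, and its time range is
shorter by a factor $\ln\ln(1/\e)$, which is lost in Lemma~\ref{l5}.

Finally, nothing is proved here about $t\to\infty$ at fixed $\e$, so
noise at arbitrarily low frequencies is neither established nor excluded.
One expects a wake to grow exponentially and to involve most of the
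particles near its origin after a time of order $\ln(1/\e)$. Wakes should
then meet with high probability. To go further one would have to show
that their interference cancels on average.

\begin{thebibliography}{99}

\bibitem{kr} N. S. Krylov, {\it Works on the Foundations of Statistical
Physics} (Princeton University Press, 1979).

\bibitem{k} Yu. E. Kuzovlev, ``From shock waves to Brownian motion and
1/f-noise in gas'', arXiv:0705.4580.

\bibitem{k2} Yu. E. Kuzovlev, Sov. Phys. JETP {\bf 67}, 2469 (1988);
arXiv:0802.0288; arXiv:1001.1558.

\bibitem{lan} O. E. Lanford, Lecture Notes in Physics {\bf 38}, 1 (1975).

\bibitem{blls} H. van Beijeren, O. E. Lanford, J. L. Lebowitz and
H. Spohn, J. Stat. Phys. {\bf 22}, 237 (1980).

\bibitem{bgs} T. Bodineau, I. Gallagher and L. Saint-Raymond, Invent.
Math. {\bf 203}, 493 (2016); arXiv:1305.3397.

\bibitem{fou} F. Foug\`eres, arXiv:2404.03266; arXiv:2605.19694.

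\bibitem{bgss} T. Bodineau, I. Gallagher, L. Saint-Raymond and
S. Simonella, ``Long-time correlations for a hard-sphere gas at
equilibrium'', arXiv:2012.03813.

\bibitem{dhm} Y. Deng, Z. Hani and X. Ma, arXiv:2408.07818;
arXiv:2503.01800. For a survey see T. Bodineau, I. Gallagher,
L. Saint-Raymond and S. Simonella, arXiv:2602.04407.

\bibitem{oai} OpenAI, ``Hard-sphere fluctuations on the regular Boltzmann
lifespan'', preprint (2026), github.com/openai/math.

\bibitem{lt} C. Lutsko and B. T\'oth, Commun. Math. Phys. {\bf 379}, 589
(2020).

\bibitem{ms} K. Matthies and T. Syntaka, arXiv:2405.04449.

\bibitem{bb} A. D. Barbour and T. C. Brown, Stoch. Proc. Appl. {\bf 43},
9 (1992).

\bibitem{kls} Yu. M. Kabanov, R. Sh. Liptser and A. N. Shiryaev, Theory
Probab. Appl. {\bf 28}, 303 (1984).

\bibitem{bck} E. P. Bernard, C. Chanal and W. Krauth, ``Damage spreading
and coupling in Markov chains'', arXiv:1010.1195.

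\bibitem{apst} K. Aoki, M. Pulvirenti, S. Simonella and T. Tsuji,
arXiv:1408.6571; M. Pulvirenti and S. Simonella, arXiv:2005.09962.

\bibitem{al} R. K. Alexander, {\it The Infinite Hard-Sphere System},
Ph.D. thesis, University of California, Berkeley (1975).

\bibitem{cip} C. Cercignani, R. Illner and M. Pulvirenti, {\it The
Mathematical Theory of Dilute Gases} (Springer, 1994).

\bibitem{nz} X. X. Nguyen and H. Zessin, Math. Nachr. {\bf 88}, 105
(1979).

\bibitem{grad} H. Grad, in {\it Rarefied Gas Dynamics}, Vol.~I (Academic
Press, 1963), p.~26.

\bibitem{kv} C. Kipnis and S. R. S. Varadhan, Commun. Math. Phys.
{\bf 104}, 1 (1986).

\end{thebibliography}

\end{document}
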